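\documentclass[11pt,preprint]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{con}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\bR}{{\mathbb{R}}}
\newcommand{\bC}{{\mathbb{C}}}
\newcommand{\bQ}{{\mathbb{Q}}}
\newcommand{\bP}{{\mathbb{P}}}
\newcommand{\Y}{{\mathcal{Y}}}
\newcommand{\per}{\operatorname{per}}

\begin{document}

\begin{frontmatter}

\title{The Number of Realisations of a Rigid Graph in the Plane and on the Cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every graph on $n\geq 3$ vertices which is minimally rigid in the plane has $2^{n-3}$ pairwise non-congruent generic real realisations with the same edge lengths. This is best possible and confirms, in a stronger form, a conjecture of Jackson and Owen. For an arbitrary rigid graph, in the plane or on a circular cylinder, we show that the number of realisations is bounded above and below by exponentials in one parameter, which is read off from the components of a sparsity matroid. These bounds are quantitative versions of the characterisations of global rigidity. Finally we prove that computing the number of complex realisations in the plane exactly is $\#P$-hard.
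\end{abstract}

\end{frontmatter}

\section{Introduction}

For $l\in\{2,3\}$ a multigraph $G=(V,E)$ is \emph{$(2,l)$-tight} if it has $2|V|-l$ edges and no set $X\subseteq V$ which induces an edge induces more than $2|X|-l$ of them. The $(2,3)$-tight graphs are the minimally rigid graphs in the plane \cite{PG}, \cite{Lam}. On at least four vertices, the simple $(2,2)$-tight graphs are the minimally rigid graphs on the cylinder $\Y=S^1\times\bR\subset\bR^3$ \cite{NOP}.

The edge lengths of a generic rigid framework determine it up to finitely many possibilities, and in both settings it is known when there is only one. In the plane this is the theorem of Hendrickson \cite{Hdk}, Connelly \cite{Con} and Jackson and Jord\'an \cite{JJ}. On the cylinder Nixon \cite{Nix} conjectured that uniqueness is equivalent to connectedness of the simple $(2,2)$-sparsity matroid, and this was proved by Jackson and Nixon \cite{JN}. In this paper we determine how quickly the number of realisations grows when these conditions fail.

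Let $G$ be rigid in the plane. Write $r(G)$ for the maximum, over generic $p$, of the number of congruence classes of real frameworks equivalent to $(G,p)$. Write $c(G)$ for the number of classes of complex frameworks equivalent to $(G,p)$. This number is finite and is the same for all generic $p$ \cite{JO}, so $r(G)\leq c(G)$. Jackson and Owen \cite{JO} proved that $r(G)\geq 2^{n-3}$ for every \emph{planar} $(2,3)$-tight graph on $n$ vertices. They conjectured that $c(G)\geq 2^{n-3}$ without planarity. We prove the conjecture, with all the realisations real.

\begin{thm}\label{thm:laman}
Let $G$ be a $(2,3)$-tight graph on $n\geq3$ vertices. Then $G$ has $2^{n-3}$ generic frameworks in $\bR^2$ which are pairwise equivalent and pairwise non-congruent. In particular $c(G)\geq r(G)\geq 2^{n-3}$.
\end{thm}

Equality holds for every graph built from a triangle by repeatedly adding vertices of degree $2$.

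For graphs with redundant edges we use the connected components of the rigidity matroid of $G$. A \emph{bridge} is an edge which lies in no circuit of the matroid. The subgraphs formed by the remaining components are the \emph{non-trivial components}. In the plane, for a non-trivial component $H$, let $b(H)$ be the sum, over all pairs $\{u,v\}\subset V(H)$, of one less than the number of connected components of the graph $H-\{u,v\}$. If $G$ has $m$ bridges and $h$ non-trivial components then put
\[ \kappa(G)=\frac{m+3h-3}{2}+\sum_H b(H). \]

\begin{thm}\label{thm:plane}
Let $G$ be a graph on at least $3$ vertices which is rigid in the plane and let $\kappa=\kappa(G)$. Then
\[ 2^{\kappa}\leq r(G)\leq c(G)\leq \binom{2\kappa+1}{\kappa}\leq 4^{\kappa}. \]
\end{thm}

Here $\kappa=n-3$ if $G$ is $(2,3)$-tight. At the other extreme $\kappa=0$ exactly when $G$ is a triangle or is $3$-connected with a connected rigidity matroid, that is when $G$ is globally rigid.

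On the cylinder let $r_\Y(G)$ be the maximum, over generic $p$, of the number of real frameworks on $\Y$ equivalent to $(G,p)$, counted up to isometries of $\Y$.

\begin{thm}\label{thm:cyl}
Let $G$ be a graph on $n\geq4$ vertices which is rigid on $\Y$. Suppose that $G$ has $m$ bridges and $h$ non-trivial components in the simple $(2,2)$-sparsity matroid and let $\kappa=m/2+h-1$. Then
\[ 2^{\kappa}\leq r_\Y(G)\leq 8^{\kappa+1}. \]
In particular $r_\Y(G)\geq 2^{n-2}$ if $G$ is $(2,2)$-tight.
\end{thm}

This time $\kappa=0$ is precisely the connectedness condition of \cite{Nix}.

Both parameters can be computed in polynomial time. Thus Theorem \ref{thm:plane} determines $\log r(G)$ and $\log c(G)$ efficiently to within a factor of $2$. Jackson and Owen \cite{JO} also raised the problem of determining $c(G)$ exactly. Our last result shows that this is intractable.

\begin{thm}\label{thm:hard}
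Computing $c(G)$ for a $(2,3)$-tight graph $G$ is $\#P$-hard.
\end{thm}

\subsection{Outline}

Our frameworks are almost collinear, with the vertices clustered at widely separated scales according to a binary tree. At each branch point of the tree one cluster is displaced sideways from the other. In a suitable limit the edge lengths depend only on the squares of these displacements, and the length equations become linear in those squares. If the linear system is non-singular then the signs of the displacements can be chosen independently.

In Section \ref{sec:hier} we show that every tight graph has a tree with a non-singular system. In Section \ref{sec:real} we pass from the limit to frameworks and prove Theorem \ref{thm:laman}. Section \ref{sec:comp} deals with redundant edges and contains the proofs of Theorems \ref{thm:plane} and \ref{thm:cyl}. In Section \ref{sec:hard}, which is independent of the other sections, we prove Theorem \ref{thm:hard}.

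\subsection{Comparing Bounds}

Borcea and Streinu \cite{BS} proved that $c(G)\leq\frac12\binom{2n-4}{n-2}$ for $(2,3)$-tight graphs. Our upper bound in the plane applies their argument to a smaller variety. For graphs with a connected rigidity matroid the exact value $r(G)=c(G)=2^{b(G)}$ is known \cite{JJS}, \cite{JO}, and we use it. We likewise use \cite{JN} for the upper bound on the cylinder. Capco et al.\ \cite{Cap} gave an exponential time recursion for $c(G)$, and Clarke et al.\ \cite{Cla} expressed it as a tropical intersection number. Higher dimensions are studied in \cite{GKT} and \cite{DNS}. As far as we know, no exponential lower bound valid for all $(2,3)$-tight graphs was available, even over $\bC$.

Limits in which vertices collide appear in Tay's proof of Laman's theorem \cite{Tay}. Bernstein and Krone \cite{BK} used Henneberg moves to construct pairs of rooted trees which certify rigidity tropically. Our trees are in the same spirit, but the scaling is chosen so that many realisations share a single certificate. Permanents were used to bound $c(G)$ from above by Bartzos, Emiris and Schicho \cite{BES}. For Theorem \ref{thm:hard} we construct graphs for which a bound of that kind is almost attained.

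\subsection{Preliminaries}

Graphs are simple, multigraphs may have parallel edges, and $n=|V|$. A \emph{framework} $(G,p)$ assigns a point $p(v)$ of $\bR^2$, $\bC^2$ or $\Y$ to each vertex. Let $\ell_{ab}(p)$ be the sum of the squares of the coordinates of $p(b)-p(a)$. Two frameworks are \emph{equivalent} if $\ell_{ab}$ agrees for all edges $ab$, and \emph{congruent} if it agrees for all pairs $a,b$. A framework is \emph{generic} if its coordinates generate a field of transcendence degree $2n$ over $\bQ$. A graph is \emph{rigid} if it has a spanning subgraph which is $(2,3)$-tight (in the plane) or $(2,2)$-tight (on $\Y$).

\begin{lem}\label{lem:generic}
Let $(G,p_1),\dots,(G,p_t)$ be equivalent frameworks in $\bR^2$ at which the map $p\mapsto(\ell_e(p))_{e\in E}$ is a submersion. Then there are equivalent generic frameworks $(G,q_1),\dots,(G,q_t)$ with each $q_i$ arbitrarily close to $p_i$.
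\end{lem}

\begin{proof}
The non-generic frameworks form a null set, and near $p_i$ the map is a projection in suitable coordinates. By Fubini's theorem almost every nearby vector of squared lengths has a generic preimage near $p_i$. Choose a vector for which this holds for every $i$.
\end{proof}

\section{Admissible Hierarchies}\label{sec:hier}

\subsection{Basic Properties of Hierarchies}

A \emph{hierarchy} on $V$ is a rooted tree with leaf set $V$ in which every other node has a left child and a right child. We call these $n-1$ other nodes \emph{forks}. For distinct $a,b\in V$ let $a\wedge b$ be their lowest common ancestor. Put $s_{ab}=1$ if $b$ lies under the right child of $a\wedge b$, and $s_{ab}=-1$ otherwise. A \emph{signed hierarchy} also has a sign $\varepsilon_v\in\{\pm1\}$ for each $v\in V$. An unsigned hierarchy is regarded as having all signs equal to $1$.

Take a variable $w_v$ for each vertex $v$ and a variable $\eta_f$ for each fork $f$. Define linear forms
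\[ \mu_{ab}=\varepsilon_a\varepsilon_b s_{ab}\,\eta_{a\wedge b}, \qquad \rho_{ab}=w_b-w_a+\mu_{ab}. \]
Both change sign when $a$ and $b$ are exchanged. The hierarchy is \emph{admissible} for $G$ if the forms $\rho_{ab}$, one for each edge $ab$, are linearly independent.

Suppose we have a hierarchy on $V-v$ and $a\in V-v$. To \emph{insert $v$ at $a$} is to replace the leaf $a$ by a fork with children $a$ and $v$, and to choose a sign $\varepsilon_v$. The forms for pairs in $V-v$ are unchanged. The new variable $\eta_{a\wedge v}$ occurs only in $\rho_{va}$, and for $b\neq a,v$ we have
\begin{equation}\label{eq:insert}
\rho_{vb}=w_b-w_v+\varepsilon_v\varepsilon_a\mu_{ab}.
\end{equation}

\begin{lem}\label{lem:insert}
Take an admissible signed hierarchy for $G-v$, let $S$ be the span of the forms of the edges of $G-v$, and insert $v$ at a neighbour $a$.
\begin{enumerate}
\item If $v$ has degree $2$ then the result is admissible for $G$.
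\item If $v$ has degree $3$, with neighbours $a,b,c$, then the result is admissible for $G$ if and only if
\[ w_b-w_c+\varepsilon_v\varepsilon_a(\mu_{ab}+\mu_{ca})\notin S. \]
\end{enumerate}
\end{lem}

\begin{proof}
Consider a linear dependence among the forms of $G$. The variable $\eta_{a\wedge v}$ shows that $\rho_{va}$ has coefficient $0$. The variable $w_v$ then shows that the coefficients of the other forms $\rho_{vb}$ sum to $0$. This proves 1. For 2, note that by (\ref{eq:insert}) the displayed form is $\rho_{vb}-\rho_{vc}$.
\end{proof}

\subsection{$(2,3)$-tight graphs}

\begin{prop}\label{prop:23}
Every $(2,3)$-tight graph has an admissible unsigned hierarchy.
\end{prop}

\begin{proof}
We use induction, the case $K_2$ being clear. If $n\geq3$ then $G$ has a vertex $v$ of degree $2$ or $3$. If the degree is $2$ then $G-v$ is $(2,3)$-tight and Lemma \ref{lem:insert} applies.

Otherwise the neighbours of $v$ can be labelled $a,b,c$ so that $G-v+ab$ is $(2,3)$-tight \cite{Lam}. Take an admissible hierarchy for this graph and define $S$ as in Lemma \ref{lem:insert}. Then $\rho_{ab}\notin S$. The forms to be tested when $v$ is inserted at $a$, $b$ and $c$ are respectively
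\[ \rho_{ab}+\rho_{ca},\qquad \rho_{bc}+\rho_{ab},\qquad \rho_{ca}+\rho_{bc}. \]
The first two minus the third give $2\rho_{ab}$. Hence one of them lies outside $S$, and the corresponding insertion is admissible.
\end{proof}

\subsection{$(2,2)$-tight graphs}

Removing a vertex of degree $3$ from a simple $(2,2)$-tight graph in the same way may force a parallel edge. We therefore prove a statement about multigraphs, in which the extra edges have a free coefficient.

\begin{prop}\label{prop:22}
Let $G$ be a $(2,2)$-tight multigraph and let $D$ be a set of edges of $G$, no two of them parallel. Then there are a signed hierarchy and real numbers $\gamma_e$, with $\gamma_e=1$ for $e\in D$, such that the forms
\[ w_b-w_a+\gamma_e\mu_{ab},\qquad e=ab\in E, \]
are linearly independent. In particular every simple $(2,2)$-tight graph has an admissible signed hierarchy.
\end{prop}

\begin{proof}
We use induction, starting from $n=1$. For $n\geq2$, $G$ is the union of two edge-disjoint spanning trees \cite{NW}, so it has a vertex $v$ of degree $2$ or $3$. If two edges at $v$ are parallel then choose one of them which is not in $D$ and give it $\gamma_e=0$. Give all other edges at $v$ the value $\gamma_e=1$. If the parallel pair joins $v$ to $a$, and we insert $v$ at $a$, then its two forms have the same span as $w_a-w_v$ and $\eta_{a\wedge v}$. If there is no parallel pair at $v$ then the proof of Lemma \ref{lem:insert} applies unchanged. These observations settle the case of degree $2$, where $G-v$ is $(2,2)$-tight.

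Let $v$ have degree $3$. Then $v$ is a leaf of one tree and has two distinct neighbours $a,b$ in the other, so $G-v+ab$ is $(2,2)$-tight. Apply induction to it, leaving the new edge out of $D$. Let $S$ be the span of the forms of $G-v$. Since the form of the new edge is not in $S$,
\begin{equation}\label{eq:notboth}
S \mbox{ does not contain both } w_b-w_a \mbox{ and } \mu_{ab}.
\end{equation}

Suppose first that $v$ has a parallel pair, say to $a$, and insert $v$ at $a$. Modulo the forms of this pair, the form of $vb$ is $w_b-w_a+\varepsilon_v\varepsilon_a\mu_{ab}$. By (\ref{eq:notboth}) this lies outside $S$ for some choice of $\varepsilon_v$, as required.

Now suppose that $v$ has a third neighbour $c$. If insertion at $a$ fails for both signs then $S$ contains $w_b-w_c$ and $\mu_{ab}+\mu_{ca}$. If the insertions at $b$ and $c$ also fail then $S$ contains $w_a-w_b$, $\mu_{bc}+\mu_{ab}$ and $\mu_{ca}+\mu_{bc}$. Hence $S$ contains $\mu_{ab}$, contradicting (\ref{eq:notboth}).
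\end{proof}

\section{Realising Hierarchies}\label{sec:real}

\subsection{Separating the scales}

Fix a hierarchy on $V$. For a fork $f$ let $|f|$ be its distance from the root, so that $0\leq|f|\leq n-2$. Let $\chi_f\in\bR^V$ be the indicator vector of the vertices under the right child of $f$. These vectors and the all-ones vector form a basis of $\bR^V$.

Given $\delta>0$ and a real number $\zeta_f$ for each fork, put
\begin{equation}\label{eq:xz}
x=\sum_f\delta^{2|f|}\chi_f,\qquad z=\sum_f\delta^{|f|}\zeta_f\chi_f.
\end{equation}
Below, $O(\delta)$ denotes $\delta$ times a function which is analytic in $(\delta,w,\zeta)$ near $\delta=0$. When a pair $a,b$ is understood we write $\Delta x=x_b-x_a$, and similarly $\Delta z$ and $\Delta w$.

\begin{lem}\label{lem:scales}
Let $a,b\in V$ be distinct and let $f=a\wedge b$. Then
\[ \Delta x=\delta^{2|f|}(s_{ab}+O(\delta)),\qquad \Delta z=\delta^{|f|}(s_{ab}\zeta_f+O(\delta)), \]
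and hence $(\Delta z)^2/\Delta x=s_{ab}\zeta_f^2+O(\delta)$.
\end{lem}

\begin{proof}
We have $\chi_f(b)-\chi_f(a)=s_{ab}$. Any other fork $g$ with $\chi_g(a)\neq\chi_g(b)$ is a descendant of $f$, so $|g|>|f|$.
\end{proof}

Orient the edges of $G$ arbitrarily. We write $\rho(w,\eta)$ for the vector of the forms of the edges, and $\zeta^2$ for the vector with entries $\zeta_f^2$.

\subsection{Proof of Theorem \ref{thm:laman}}

\begin{proof}[Proof of Theorem \ref{thm:laman}]
By Proposition \ref{prop:23} there is an admissible unsigned hierarchy. Let $f_0$ be its root and fix $v_0\in V$. The map $\rho:\bR^{2n-1}\to\bR^{E}$ is surjective. Its kernel contains the vector with $w$ constant and $\eta=0$. It also contains the vector with $w=\chi_{f_0}$, $\eta_{f_0}=-1$ and all other $\eta_f=0$. Hence $\rho$ restricts to an isomorphism on the subspace $w_{v_0}=\eta_{f_0}=0$. From now on we take $w_{v_0}=\zeta_{f_0}=0$, which leaves $2n-3$ variables $(w,\zeta)$.

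Define a framework by
\[ p(v)=(X_v,Y_v)=\Big(x_v+\tfrac12\delta^{2n}w_v,\ \delta^nz_v\Big). \]
For each edge $ab$, Lemma \ref{lem:scales} gives
\begin{align*}
F_{ab}(\delta,w,\zeta):=\frac{\ell_{ab}(p)-(\Delta x)^2}{\delta^{2n}\Delta x}
&=\Delta w+\frac{(\Delta z)^2}{\Delta x}+\frac{\delta^{2n}(\Delta w)^2}{4\Delta x}\\
&=\rho_{ab}(w,\zeta^2)+O(\delta).
\end{align*}
The vector $x$ depends only on $\delta$. So, for fixed small $\delta>0$, prescribing $F=(F_e)_{e\in E}$ is the same as prescribing the edge lengths.

Let $y_0=\rho(0,\mathbf 1)$, where $\mathbf 1$ has entry $1$ at each of the $n-2$ forks other than $f_0$. At $\delta=0$ the equation $F=y_0$ has the solutions $(w,\zeta)=(0,\sigma)$ for all $\sigma\in\{\pm1\}^{n-2}$. At each of them the Jacobian with respect to $(w,\zeta)$ is non-singular. By the implicit function theorem they extend to non-singular solutions for all small $\delta>0$. We obtain $2^{n-2}$ equivalent real frameworks $(G,p^\sigma)$, and the edge length map is a submersion at each of them.

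It remains to see which of these are congruent. Let $f\neq f_0$ be a fork. Choose $a,b,c\in V$ such that $a\wedge b=f$, $s_{ab}=1$ and $a\wedge c$ is the parent of $f$. By Lemma \ref{lem:scales},
\[ (X_c-X_a)(Y_b-Y_a)-(X_b-X_a)(Y_c-Y_a)=\delta^{n+3|f|-2}(s_{ac}\zeta_f+O(\delta)). \]
Thus, for small $\delta$, the orientation of the triple $a,b,c$ in $p^\sigma$ determines $\sigma_f$. An isometry preserves all orientations or reverses all of them, so $p^\sigma$ and $p^{\sigma'}$ can be congruent only if $\sigma'=\pm\sigma$. Hence $2^{n-3}$ of the frameworks are pairwise non-congruent. This is an open condition, and Lemma \ref{lem:generic} completes the proof.
\end{proof}

\subsection{Frameworks on the cylinder}

We write a point of $\Y$ as $(\cos\theta,\sin\theta,Z)$. The isometries of $\Y$ are the maps $(\theta,Z)\mapsto(\pm\theta+\theta_0,\pm Z+Z_0)$. We call such a map a \emph{translation} if both signs are positive.

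Given a hierarchy and $U\subseteq V$, let $\Phi(U)$ be the set of forks $a\wedge b$ with $a,b\in U$ distinct. These are the forks of the hierarchy induced on $U$, so $|\Phi(U)|=|U|-1$.

\begin{prop}\label{prop:cyl}
Let $G$ be a simple $(2,2)$-tight graph with $n\geq4$. Then there are a hierarchy on $V$ and equivalent frameworks $(G,p^\sigma)$ on $\Y$, indexed by the sign vectors $\sigma$ on its $n-1$ forks, with the following properties.
\begin{enumerate}
\item The framework $p^{\mathbf 1}$ is generic.
\item If an isometry of $\Y$ maps $p^\sigma$ to $p^{\sigma'}$ then $\sigma'=\pm\sigma$.
\item If $U$ induces a $(2,2)$-tight subgraph and $\sigma$ is constant on $\Phi(U)$ then $p^\sigma|_U$ is congruent to $p^{\mathbf 1}|_U$.
\end{enumerate}
\end{prop}

\begin{proof}
Take an admissible signed hierarchy from Proposition \ref{prop:22}. Fix $v_0\in V$ and set $w_{v_0}=0$, so that $\rho$ becomes an isomorphism $\bR^{2n-2}\to\bR^E$. Choose $\phi_v\in\{0,\pi\}$ with $\cos\phi_v=\varepsilon_v$ and define $p$ by
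\[ \theta_v=\phi_v+\delta x_v+\tfrac12\delta^{2n-1}w_v,\qquad Z_v=\delta^nz_v. \]
For an edge $ab$ put $\varepsilon=\varepsilon_a\varepsilon_b$, $A=\delta\Delta x$ and $B=\frac12\delta^{2n-1}\Delta w$. Then $\ell_{ab}(p)=2-2\varepsilon\cos(A+B)+\delta^{2n}(\Delta z)^2$. Since $B/A=O(\delta)$, we have
\[ 2\cos A-2\cos(A+B)=4\sin(A+B/2)\sin(B/2)=\delta^{2n}\Delta x\,\Delta w\,(1+O(\delta)). \]
Together with Lemma \ref{lem:scales} this gives
\begin{equation}\label{eq:cyl}
F_{ab}(\delta,w,\zeta):=\frac{\ell_{ab}(p)-2+2\varepsilon\cos A}{\varepsilon\,\delta^{2n}\Delta x}=\rho_{ab}(w,\zeta^2)+O(\delta).
\end{equation}
Let $y_0=\rho(0,\mathbf 1)$. For $(\delta,y)$ near $(0,y_0)$ the equation $F=y$ has a unique solution near each point $(0,\sigma)$. For $\delta>0$ these solutions give equivalent frameworks $p^\sigma$. In $p^\sigma$ the sign of $Z_b-Z_a$ is $s_{ab}\sigma_{a\wedge b}$, which proves 2.

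For 3, write the restriction of $z$ to $U$, up to an additive constant, as $\sum_{f\in\Phi(U)}\delta^{|f|}\zeta'_f\chi_f|_U$. If $a$ and $b$ are the leftmost vertices of $U$ under the left and right children of $f\in\Phi(U)$ then $z_b-z_a=\delta^{|f|}\zeta'_f$. Hence $\zeta'_f=\zeta_f+O(\delta)$ by Lemma \ref{lem:scales}.

The functions $F_e$, for the edges $e$ induced by $U$, depend only on $\delta$, on $\zeta'$, and on $w|_U$ modulo constants. The same calculation shows that (\ref{eq:cyl}) holds for them in these variables. The corresponding forms $\rho_e$ are $2|U|-2$ independent forms in $2|U|-2$ variables. So, for $(\delta,y)$ near $(0,y_0)$, the equations $F_e=y_e$ for these edges have only one solution near $(w|_U,\zeta')=(0,\mathbf 1)$. If $\sigma=1$ on $\Phi(U)$ it follows that $p^\sigma|_U$ is a translate of $p^{\mathbf 1}|_U$. If $\sigma=-1$ on $\Phi(U)$ the same holds after the reflection $Z\mapsto-Z$.

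Finally fix a small $\delta>0$. As $y$ varies near $y_0$, the translates of $p^{\mathbf 1}$ fill an open subset of $\Y^V$. One of them is generic, and translating $p^{\mathbf 1}$ affects neither 2 nor 3.
\end{proof}

\section{Matroid Components and Rigid Graphs}\label{sec:comp}

\subsection{Proof of Theorem \ref{thm:plane}}

We recall the structure of graphs whose rigidity matroid in the plane is connected. Part 1 below is the decomposition into cleavage units from \cite[Section 3]{JJ}. Part 2 is from \cite{JO}; the real case is in \cite{JJS}.

\begin{thm}[\cite{JJ}, \cite{JJS}, \cite{JO}]\label{thm:units}
Let $H$ be a non-trivial component in the plane and let $b=b(H)$.
\begin{enumerate}
\item $H$ is rigid and $V(H)$ is the union of sets $B_0,\dots,B_b$, called \emph{units}, each of size at least $4$. Every edge of $H$ lies in a unit. For $i\geq1$ the set $B_i\cap(B_0\cup\dots\cup B_{i-1})$ consists of two vertices, which lie in a common earlier unit.
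\item $c(H)=2^b$, the realisations being obtained by reflections in the lines through these pairs. In particular a complex framework equivalent to a generic $(H,p)$ is congruent to $p$ on each unit.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Rank is additive over components, so $2n-3=m+\sum_H(2|V(H)|-3)$. By Theorem \ref{thm:units} the units of $H$ satisfy $\sum_i(|B_i|-3)=|V(H)|-3-b(H)$. Summing over the units $B$ of all non-trivial components we obtain
\begin{equation}\label{eq:kappa}
\kappa=n-3-\sum_B(|B|-3).
\end{equation}
For each component let $P_0$ be any pair of vertices in $B_0$, and let $P_i$ be the pair which $B_i$ shares with the earlier units.

We begin with the lower bound. Let $T_H$ consist of an edge on $P_0$ together with all edges between $B_i\setminus P_i$ and $P_i$, for $0\leq i\leq b(H)$. This graph is built from an edge by adding vertices of degree $2$, so it is $(2,3)$-tight on $V(H)$. Form $G'$ from $G$ by replacing each $H$ by $T_H$. Then $G'$ is rigid and has at most $2n-3$ edges, so it is $(2,3)$-tight.

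Take the $2^{n-3}$ generic frameworks of $G'$ given by Theorem \ref{thm:laman}, and sort them by the congruence classes of their restrictions to the units. Once the classes on $B_0,\dots,B_{i-1}$ are known, so is the distance between the vertices of $P_i$. Each other vertex of $B_i$ then has two possible positions relative to $P_i$. Allowing for reflection, there are at most $2^{|B_i|-3}$ possible classes on $B_i$. By (\ref{eq:kappa}), some $2^\kappa$ of the frameworks are congruent to each other on every unit. They also agree on the lengths of the bridges, so they are equivalent as frameworks of $G$. Hence $r(G)\geq2^\kappa$.

For the upper bound let $p$ be generic. Let $K$ be the space of functions $V\to\bC$ whose restriction to each unit is an affine function of $p$. By Theorem \ref{thm:units}, $K$ contains both coordinates of every complex framework equivalent to $(G,p)$.

We claim that $\dim K\leq\kappa+3$. Regard an element of $K^2$ as an assignment of velocities to the vertices. It is affine on each unit, so it is an infinitesimal isometry of that unit as soon as it preserves, to first order, the distances in one triple of the unit. Choose a triple in $B_i$ containing $P_i$. We need three linear conditions for $B_0$, two more for each later unit, and one for each bridge. In total $m+3h+2\sum_Hb(H)=2\kappa+3$ conditions force an element of $K^2$ to be an infinitesimal motion of $(G,p)$. Since $G$ is rigid, $2\dim K-(2\kappa+3)\leq3$. This proves the claim.

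Let $K'$ be $K$ modulo constants. For a framework with coordinates $X,Y\in K$, put $\alpha=X+iY$ and $\beta=X-iY$. Then $\ell_{ab}=\Delta\alpha\,\Delta\beta$ is a linear function of $\alpha\otimes\beta\in K'\otimes K'$. The congruence class determines, and is determined by, the symmetric product $\alpha\beta$. By unique factorisation each class therefore corresponds to the pair of tensors $\alpha\otimes\beta$ and $\beta\otimes\alpha$.

For a framework equivalent to $(G,p)$ these two tensors are distinct. Otherwise $\alpha$ and $\beta$ would be proportional, and the squared edge lengths would have transcendence degree at most $n-1<2n-3$. Thus an affine subspace meets the variety of tensors of rank at most $1$ in exactly $2c(G)$ points. This variety is the cone over a Segre variety, and its degree is at most $\binom{2\kappa+2}{\kappa+1}$ since $\dim K'\leq\kappa+2$. By B\'ezout's inequality
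\[ c(G)\leq\frac12\binom{2\kappa+2}{\kappa+1}=\binom{2\kappa+1}{\kappa}\leq4^\kappa.\qedhere \]
\end{proof}

\subsection{Proof of Theorem \ref{thm:cyl}}

A non-trivial component $H$ of the simple $(2,2)$-sparsity matroid has at least $5$ vertices, and is $2$-connected and redundantly rigid on $\Y$ \cite{Nix}. By \cite{JN} every framework on $\Y$ equivalent to a generic $(H,p)$ is congruent to it. We also use two results from \cite{JMN}. A framework on $\Y$ which is congruent to a generic framework on at least $5$ vertices is its image under an isometry of $\Y$. Moreover every framework equivalent to a generic framework of a rigid graph on $\Y$ is infinitesimally rigid.

\begin{proof}[Proof of Theorem \ref{thm:cyl}]
Additivity of rank gives $2n-2=m+\sum_H(2|V(H)|-2)$, and so
\[ \kappa+1=n-1-\sum_H(|V(H)|-2). \]
Let $G'$ be a spanning $(2,2)$-tight subgraph of $G$. It contains every bridge, and each set $V(H)$ induces a $(2,2)$-tight subgraph of it. Apply Proposition \ref{prop:cyl} to $G'$. Requiring $\sigma$ to be constant on $\Phi(V(H))$ amounts to $|V(H)|-2$ equalities between signs. Hence at least $2^{\kappa+1}$ sign vectors satisfy this requirement for every $H$. By part 3 the corresponding frameworks of $G$ are all equivalent to the generic framework $(G,p^{\mathbf 1})$. By part 2 they give $r_\Y(G)\geq2^\kappa$.

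For the upper bound let $(G,q)$ be equivalent to a generic $(G,p)$. On each $V(H)$, $q$ is the image of $p$ under an isometry of $\Y$. There are $4^h$ choices for the signs in these isometries; fix one. Call the connected components of the graph obtained by deleting all bridges \emph{pieces}, and let there be $k$ of them. On each piece $q$ is now determined up to translation. Translating the pieces independently preserves all lengths other than those of the bridges, so rigidity gives $2(k-1)\leq m$.

Fix one piece, and describe the translation of each other piece by the three unknowns $\cos\theta_0$, $\sin\theta_0$ and $Z_0$. The identities $\cos^2\theta_0+\sin^2\theta_0=1$ and the lengths of the bridges give equations of degree at most $2$ in at most $3m/2$ unknowns. By infinitesimal rigidity the Jacobian is injective at each real solution, so each is an isolated complex solution. B\'ezout's inequality allows at most $2^{3m/2}$ of these. Thus $r_\Y(G)\leq4^h8^{m/2}\leq8^{\kappa+1}$.
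\end{proof}

\section{Counting Realisations Exactly}\label{sec:hard}

\subsection{The construction}

Let $M$ be an $N\times N$ matrix of zeros and ones with exactly three ones in each row and column. Its permanent satisfies $1\leq\per M\leq3^N$, and computing it is $\#P$-hard \cite{DL}. Put $k=3N+4$.

Define a graph $G_M$ as follows. Start with a triangle $o_0o_1o_2$, a vertex $c_j$ for each column $j$ and a vertex $r_i$ for each row $i$. Whenever $M_{ij}=1$ add a path $P_{ij}$ on $2k$ vertices, whose first vertex is $c_j$ and whose other vertices are new, and join its last vertex to $r_i$. Finally join the $l$-th vertex of each path to $o_{l\bmod3}$, so that each $c_j$ is joined once to $o_1$.

We call the vertices of the paths \emph{cranks}, and the neighbour of a crank in the triangle its \emph{centre}. The \emph{middle edge} of $P_{ij}$ separates a \emph{column half} from a \emph{row half}, each with $k$ vertices. There are $C=N+3N(2k-1)$ cranks. So $G_M$ has $3+C+N$ vertices and $3+2C+2N=2|V|-3$ edges. Put
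\[ Q=4^N2^{3N(2k-1)}. \]

We use coordinates $(\alpha,\beta)$ on $\bC^2$ in which squared distance is $\Delta\alpha\,\Delta\beta$. Fix the positions of the triangle and the squared lengths of all other edges to be algebraically independent numbers. If $G_M$ is rigid then $c(G_M)$ is the number of ways to place the remaining vertices, since each congruence class has exactly one representative with the triangle in this position.

A crank at squared distance $R$ from its centre $o$ has position $(\alpha_o+t,\beta_o+R/t)$ for a unique $t\in\bC\setminus\{0\}$. We let $t$ range over $\bP^1$ and call $0$ and $\infty$ the \emph{poles}. We also let both coordinates of each $r_i$ range over $\bP^1$. An edge of squared length $\ell$ from a point $(\alpha,\beta)$ to this crank gives the equation
\begin{equation}\label{eq:point}
(\alpha-\alpha_o-t)\big((\beta-\beta_o)t-R\big)=\ell t,
\end{equation}
which has degrees $1,1,2$ in $\alpha,\beta,t$. Consider a second crank with centre $o'\neq o$, squared radius $R'$ and parameter $s$. Put $A=\alpha_o-\alpha_{o'}$ and $B=\beta_o-\beta_{o'}$. An edge between the two cranks gives
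\begin{equation}\label{eq:crank}
(A+t-s)(Bts+Rs-R't)=\ell ts,
\end{equation}
which has degree $2$ in each of $t$ and $s$. After homogenising, the edges of the paths and the edges at the $r_i$ give a system of $C+2N$ equations on $(\bP^1)^{C+2N}$.

\begin{lem}\label{lem:upper}
The system has at most $Q\per M$ isolated solutions.
\end{lem}

\begin{proof}
We use the multihomogeneous B\'ezout bound (see \cite{BES}). It is the sum, over all bijections from equations to variables, of the product of the degree of each equation in its assigned variable.

In a non-zero term the two coordinates of $r_i$ receive two of the three edges at $r_i$, in one of two ways. The third edge is assigned, with weight $2$, to the last crank of some path $P_{i\pi(i)}$. Each edge of that path must then be assigned to its end nearer $c_{\pi(i)}$, and in particular $c_{\pi(i)}$ is used. Hence $\pi$ is a permutation. On every other path each edge must be assigned to its end further from $c_j$. All path edges have weight $2$, so each permutation $\pi$ with $M_{i\pi(i)}=1$ for all $i$ contributes $Q$.
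\end{proof}

\subsection{Producing solutions}

We will place the vertices one at a time using the following facts.

\begin{enumerate}
\item[(a)] Suppose a point of $\bC^2$ has non-zero squared distance from $o$, and $\ell$ is transcendental over the data used so far. Then (\ref{eq:point}) has two simple roots $t$. Neither is a pole and both are transcendental over that data. The crank so placed has non-zero squared distance from every point of $\bC^2$ placed earlier, since that squared distance is a non-zero Laurent polynomial in $t$.
\item[(b)] Suppose two points have non-zero squared distance. Then two circles about them, with squared radii algebraically independent over the data used so far, meet transversally in two points. The coordinates of each are algebraically independent over that data.
\item[(c)] Suppose one crank in (\ref{eq:crank}) is at a pole. Then the equation for the other has two simple roots: the same pole, and a value which is not a pole and does not depend on $\ell$. We call the latter the \emph{special root}.
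\end{enumerate}

Facts (a) and (b) are elementary. For (c), setting $t=0$ gives $Rs(A-s)=0$, and setting $t=\infty$ gives $S(B-R'S)=0$ in the coordinate $S=1/s$. So the special root places the second crank at
\begin{equation}\label{eq:special}
(\alpha_o,\ \beta_{o'}+R'/A)\qquad\mbox{or}\qquad(\alpha_{o'}+R'/B,\ \beta_o).
\end{equation}

\begin{lem}\label{lem:lower}
$G_M$ is $(2,3)$-tight and $c(G_M)\geq(1-2^{2-k})^{3N}Q\per M$.
\end{lem}

\begin{proof}
Change the squared length of every middle edge to $1/\lambda$ and multiply its equation by $\lambda$. At $\lambda=0$ the homogenised equation says that one end of the edge is at a pole. Near a point where the other end is not at a pole, it has a simple zero in the parameter of the first end. We construct non-singular solutions of the system at $\lambda=0$.

Fix a permutation $\pi$ with $M_{i\pi(i)}=1$ for all $i$. Call the column half of $P_{ij}$ \emph{leading} if $j=\pi(i)$, and call the row half leading otherwise. Let $u_1,\dots,u_k$ be the cranks of a leading half, listed outwards from the middle edge. Choose a pole and an integer $1\leq l\leq k-2$. Using (c), put $u_1,\dots,u_l$ at that pole and put $u_{l+1}$ at the special root. The centres of $u_l,u_{l+1},u_{l+2}$ are distinct, so by (\ref{eq:special}) $u_{l+1}$ has non-zero squared distance from the centre of $u_{l+2}$. Hence (a) places $u_{l+2},\dots,u_k$ in turn, each in two ways. The number of choices for this half is
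\[ 2\sum_{l=1}^{k-2}2^{k-1-l}=2^k-4. \]

The leading halves are disjoint. Together they contain every $c_j$ and two of the three neighbours of every $r_i$. Each of these vertices was placed using (a), so (b) places $r_i$ in two ways. Then (a) places the third neighbour of $r_i$ in two ways. The outer end of every remaining half has now been placed. Working inwards, (a) places its other $k-1$ cranks in $2^{k-1}$ ways, none of them at a pole.

Each step used new equations to determine new variables at a simple root. So at each of these solutions the Jacobian is block triangular with non-singular diagonal blocks. The solutions are distinct, since $\pi$ can be read off from the cranks which are at poles. Their number is
\[ 4^N\big((2^k-4)2^{k-1}\big)^{3N}\per M=(1-2^{2-k})^{3N}Q\per M. \]

By the implicit function theorem they extend to distinct non-singular solutions for small $\lambda\neq0$. We check that no crank is then at a pole. Only $u_1,\dots,u_l$ in a leading half need attention. The neighbour of $u_1$ across the middle edge is close to a value given by (a), so it is at neither a pole nor a special root. By (c), $u_1$ is not at a pole. If $l\geq2$ then, since $u_1$ is near a pole but not at it, (c) shows that $u_2$ is not at a pole either. The same argument applies to $u_3,\dots,u_l$ in turn.

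Thus the solutions are frameworks in $\bC^2$ at which the length equations have independent differentials. So $G_M$ is rigid, and by its edge count it is $(2,3)$-tight. Non-singular solutions persist when the lengths of the middle edges are perturbed to generic values, and the bound follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hard}}

\begin{proof}[Proof of Theorem \ref{thm:hard}]
The graph $G_M$ can be constructed from $M$ in polynomial time. By Lemmas \ref{lem:upper} and \ref{lem:lower},
\[ 0\leq\per M-\frac{c(G_M)}{Q}\leq3N\cdot2^{2-k}\cdot3^N<1. \]
Hence $\per M=\lceil c(G_M)/Q\rceil$.
\end{proof}

\section{Concluding Remarks}

Theorem \ref{thm:laman} also holds on the sphere. On a sphere of large radius the length equations are a small perturbation of those in the plane, so the non-singular solutions in the proof persist and remain non-congruent.

The lower bound in Theorem \ref{thm:plane} is attained for every value of $\kappa$. We do not claim that the upper bound in the plane, or either bound on the cylinder, is best possible. The reduction in Section \ref{sec:hard} counts complex solutions, and it does not settle the complexity of computing $r(G)$.

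Our method does not extend directly to higher dimensions. Proposition \ref{prop:23} depends on the Henneberg construction, and the computations in \cite{GKT} show that the corresponding bound $2^{n-4}$ is false in $\bR^3$. We expect the growth to be exponential nevertheless.

\begin{con}
For each $d\geq3$ there is a constant $a_d>1$ such that every minimally rigid graph in $\bR^d$ on $n\geq d+1$ vertices has at least $a_d^{\,n-d-1}$ generic real frameworks which are pairwise equivalent and pairwise non-congruent.
\end{con}

\end{document}
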